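\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{cla}[thm]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\RC}{\mathcal{RC}}
\newcommand{\NH}{\mathcal{NH}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\sss}{\mathrm{ss}}

\begin{document}

\title[Nonhyperbolic ergodic measures and robust cycles]{Nonhyperbolic ergodic measures with positive entropy force robust heterodimensional cycles}
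\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^1$-diffeomorphism of a closed manifold which has an ergodic measure with positive entropy and a zero Lyapunov exponent is a $C^1$-limit of diffeomorphisms with robust heterodimensional cycles. No domination, genericity or extra smoothness is assumed. This is the converse of a theorem of Bochi, Bonatti and D\'iaz. Together, the two results determine which diffeomorphisms have such measures, up to a nowhere dense set. More generally, we show that away from robust cycles the absolute value of every small Lyapunov exponent is at least the entropy, as on surfaces. The main tool is a version of the ergodic closing lemma which closes exponentially many orbit segments in nearly the same way.
\end{abstract}

\keywords{Closing lemma, entropy, heterodimensional cycle, Lyapunov exponent, nonhyperbolic measure}
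\subjclass[2020]{37D25, 37D30, 37C20, 37C29}

\maketitle

\section{Introduction}

This paper is about the following question: \emph{Which diffeomorphisms have a nonhyperbolic ergodic measure with positive entropy, and when can this be made robust?} Here an ergodic measure is \emph{nonhyperbolic} if one of its Lyapunov exponents is zero.

Bonatti, D\'iaz and Kwietniak \cite{BDK} ask how far ergodic theory detects the failure of hyperbolicity. They obtain nonhyperbolic ergodic measures with positive entropy and full support for open sets of partially hyperbolic diffeomorphisms. Their construction, like those of \cite{BBD,BDB}, starts from a robust heterodimensional cycle. But nonhyperbolic measures with positive entropy also occur where no cycle is visible. Examples are time-one maps of flows with positive entropy, and Herman's minimal diffeomorphism with positive entropy \cite{He}, which has no periodic orbit at all.

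We show that there is only one mechanism. The following is a short form of our main result, which is stated fully in Theorems~\ref{t.closure} and~\ref{t.ruelle}.

\begin{theorem*}
Let $f$ be a $C^1$-diffeomorphism of a closed manifold having a nonhyperbolic ergodic measure with positive entropy. Then every $C^1$-neighbourhood of $f$ contains a nonempty open set of diffeomorphisms, each of which has
\begin{enumerate}
\item a robust heterodimensional cycle,
\item a nonhyperbolic ergodic measure with positive entropy.
\end{enumerate}
\end{theorem*}

The zero exponent may have any multiplicity, and the support of the measure need not have a dominated splitting.

\subsection{Precise results}
Let $M$ be a closed Riemannian manifold of dimension $d$, and let $\Diff^1(M)$ be the space of its $C^1$-diffeomorphisms with the $C^1$-topology. For an ergodic measure $\mu$ we write $h(\mu)$ for its entropy and $\chi_1(\mu)\le\dots\le\chi_d(\mu)$ for its Lyapunov exponents.

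A diffeomorphism $f$ has a \emph{robust heterodimensional cycle} if it has transitive hyperbolic sets $\Gamma$ and $\Sigma$ with different stable dimensions whose continuations satisfy
\[
W^{\mathrm s}(\Gamma_g)\cap W^{\mathrm u}(\Sigma_g)\ne\emptyset
\quad\text{and}\quad
W^{\mathrm u}(\Gamma_g)\cap W^{\mathrm s}(\Sigma_g)\ne\emptyset
\]
for all $g$ near $f$. These diffeomorphisms form an open set $\RC(M)$. Let $\NH^+(M)$ be the set of diffeomorphisms having a nonhyperbolic ergodic measure with positive entropy.

\begin{thm}\label{t.closure}
For every closed manifold $M$,
\[
\overline{\NH^+(M)}=\overline{\operatorname{int}\NH^+(M)}=\overline{\RC(M)}.
\]
\end{thm}

The inclusion $\RC(M)\subset\overline{\operatorname{int}\NH^+(M)}$ is due to Bochi, Bonatti and D\'iaz \cite{BBD}. The new inclusion $\NH^+(M)\subset\overline{\RC(M)}$ comes from a quantitative statement. On a surface, Ruelle's inequality \cite{Ru} gives $h(\mu)\le\min_i|\chi_i(\mu)|$. In higher dimensions this fails, even for Anosov diffeomorphisms. For measures with a small exponent, it can fail only near robust cycles.

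\begin{thm}\label{t.ruelle}
Let $f\in\Diff^1(M)\setminus\overline{\RC(M)}$. There are a neighbourhood $\cV$ of $f$ and $\chi_0>0$ such that every ergodic measure $\mu$ of every $g\in\cV$ satisfies
\[
\min_{1\le i\le d}|\chi_i(\mu)|\ \ge\ \min\{h(\mu),\chi_0\}.
\]
\end{thm}

Call a diffeomorphism \emph{hyperbolic} if its chain recurrent set is hyperbolic. Bonatti's strong form of the Palis conjecture \cite[Conjecture 7]{Bo} says that the diffeomorphisms which are hyperbolic or lie in $\RC(M)$ are dense. Our results give it a purely ergodic formulation.

\begin{coro}\label{c.dichotomy}
Let $M$ be a closed manifold.
\begin{enumerate}
\item There is an open and dense subset of $\Diff^1(M)$ on which having a nonhyperbolic ergodic measure with positive entropy is a locally constant property, equivalent to having a robust heterodimensional cycle.
\item Bonatti's conjecture holds for $M$ if and only if the diffeomorphisms which are hyperbolic or lie in $\NH^+(M)$ are dense.
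\end{enumerate}
\end{coro}

Katok's results for surfaces \cite{Ka} also extend to every dimension, away from robust cycles.

\begin{coro}\label{c.katok}
Let $f\notin\overline{\RC(M)}$ be of class $C^r$, $r>1$, with $h_{\mathrm{top}}(f)>0$. Then $h_{\mathrm{top}}(f)$ is the supremum of the entropies of the horseshoes of $f$. Every number in $[0,h_{\mathrm{top}}(f))$ is the entropy of an ergodic measure, and
\[
\limsup_{n\to\infty}\frac1n\log\card\operatorname{Fix}(f^n)\ge h_{\mathrm{top}}(f).
\]
\end{coro}

\begin{rem}
Let $f$ be the product of the identity of a closed surface and a north--south map of a sphere. Every nearby diffeomorphism has its chain recurrent set in two normally hyperbolic surfaces, one attracting and one repelling. Hence $f\notin\overline{\RC(M)}$, although $f$ has nonhyperbolic ergodic measures. So positive entropy is needed in Theorem~\ref{t.closure}. Moreover, any affine horseshoe of the plane appears in the return map to a periodic disc, of large period, for some surface diffeomorphism close to the identity. Hence $h(\mu)$ cannot be replaced by $c\,h(\mu)$ with $c>1$ in Theorem~\ref{t.ruelle}.
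\end{rem}

\begin{rem}
We do not prove Bonatti's conjecture, and we do not answer Question~1 of \cite{BBD}, which allows measures of zero entropy. Our perturbations are small only in the $C^1$-topology. We make no claim that the robust measures have entropy close to that of the initial one.
\end{rem}

\subsection{Previous results on nonhyperbolic ergodic measures}
The first robust examples are in \cite{GIKN,KN}. For $C^1$-generic diffeomorphisms, every nonhyperbolic homoclinic class supports a nonhyperbolic ergodic measure \cite{CCGWY}, which extends \cite{DG}. Positive entropy was obtained in \cite{BBD}, full support in \cite{BDB}, and both together in \cite{BDK}. For partially hyperbolic diffeomorphisms with one-dimensional centre, minimal strong foliations and blender-horseshoes, the possible entropies are determined in \cite{DGRZ}. All these works pass from a geometric configuration to a measure. Here we go in the opposite direction.

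\subsection{Comparison of constructions of cycles}
Robust cycles can be obtained from a \emph{strong homoclinic intersection}. This is a nontrivial intersection of the strong stable and strong unstable manifolds of a periodic orbit with exactly one neutral multiplier \cite{BD}. The difficulty is to produce one.

Bonatti, Crovisier, D\'iaz and Gourmelon \cite{BCDG} do so in homoclinic classes which lack two consecutive dominated splittings, under a condition on the exponents. When domination is present, a set either lies in a locally invariant submanifold or has two points on the same strong leaf \cite{BC}. In the second case one wants to turn this connection into a periodic one. Crovisier and Pujals achieve this for certain quasi-attractors \cite{CP}; see also the discussion in \cite{BC}. These constructions of cycles take place inside homoclinic classes.

Our starting point is a measure, and there may be no periodic orbit. Ma\~n\'e's ergodic closing lemma \cite{Ma} creates one. However, the closing perturbation may disturb any other orbit from which one hopes to build a homoclinic intersection.

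\subsection{Control of the closing}
We remove this obstacle by counting. Pugh's closing perturbation is determined by a bounded number of points. Positive entropy provides exponentially many segments of some length $T$ which can be closed. So many of them are closed by almost the same perturbation, and each of these avoids the perturbation that closes any other. This is Theorem~\ref{t.closing}. It combines Ma\~n\'e's density argument with Katok's idea \cite{Ka} of counting returning segments.

We then close one segment and use a second one as a homoclinic excursion. It must leave the first along the strong unstable direction and return along the strong stable one. When these directions are dominated and no pair of segments behaves in this way, Ruelle's covering argument bounds the entropy by the central exponent. When domination fails, we instead use the exchange of directions introduced by Ma\~n\'e and developed in \cite{BV}, in the spirit of \cite{Go,BCDG}.

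\subsection*{Organisation of the paper}
Section~\ref{s.closing} contains the closing theorem. In Section~\ref{s.exits} we select the two segments, and in Section~\ref{s.linear} we build a linear model along the closed one. The perturbations are made in Section~\ref{s.strong}. The results stated above are deduced in Section~\ref{s.robust}.

\section{Orbit segments with a common closing}\label{s.closing}

In Sections~\ref{s.closing}--\ref{s.linear} we fix $f\in\Diff^1(M)$, a bound $K\ge2$ for $\|Df^{\pm1}\|$, and an ergodic measure $\mu$ with entropy $h>0$. The letter $C$ denotes constants depending only on $M$ and $K$. We write $x_t=f^t(x)$ and
\[
B_n(x,\varrho)=\{y:\dist(x_t,y_t)\le\varrho\text{ for }0\le t<n\}.
\]
A set is \emph{$(n,\varrho)$-separated} if none of its points lies in $B_n(x,\varrho)$ for another of its points $x$. The Brin--Katok theorem \cite{BK} says that, for almost every $x$, the lower and upper limits of $-\frac1n\log\mu(B_n(x,\varrho))$ both tend to $h$ as $\varrho\to0$.

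\subsection*{Eventual properties}
A property of pairs $(x,T)$ holds \emph{eventually} if, for almost every $x$, it holds for all large $T$. It holds \emph{uniformly} on a set if the threshold for $T$ can be chosen independently of $x$ in that set. Given countably many eventual properties, every set of positive measure contains a compact set of positive measure on which each of them holds uniformly.

\begin{defn}[Closing]
Let $\delta>0$ and $T>N\ge1$. A \emph{$(\delta,N)$-closing} of the segment $x_0,\dots,x_T$ is a sequence $(a_j)_{j\in\Z/T\Z}$ such that $a_j=x_j$ for $N\le j\le T$ and
\[
\dist(f(a_j),a_{j+1})\le\delta\min_{l\ne j}\dist(a_j,a_l)\qquad\text{for }0\le j<N.
\]
Note that $a_0=x_T$. The \emph{width} of the closing is $\max_{0\le j\le N}\dist(a_j,x_j)$.
\end{defn}

\begin{thm}[Common closing]\label{t.closing}
Let $0<h'<h$, let $\delta\in(0,1)$, and let $\mu(\Lambda)>0$. There are $N\ge1$ and $\varrho>0$ with the following property. For every sufficiently small $\eps>0$ there are arbitrarily large $T$, a set $Y\subset\Lambda\cap f^{-T}(\Lambda)$, and a $(\delta,N)$-closing $(a_j(x))$ of $x_0,\dots,x_T$ for each $x\in Y$, such that:
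\begin{enumerate}
\item\label{i.many} $Y$ is $(T,\varrho)$-separated and $\card Y\ge e^{h'T}$;
\item\label{i.sep} each closing has width at most $\eps$, and its $T$ points are at mutual distances at least $e^{-\eps T}$;
\item\label{i.common} $\dist(a_j(x),a_j(y))\le e^{-10\eps T}$ for all $x,y\in Y$ and $0\le j\le N$.
\end{enumerate}
\end{thm}

We need two lemmas. The first is a weak metric form of the return time estimate of Ornstein and Weiss \cite{OW}.

\begin{lem}\label{l.sep}
For each $\eps>0$, eventually $\dist(x_i,x_j)\ge e^{-\eps T}$ for all $0\le i<j\le T$.
\end{lem}

\begin{proof}
Let $m=\lfloor\eps T/(2\log K)\rfloor$. Choose $\gamma>0$ so small that $e^{2\gamma T-(h-\gamma)m}$ decays exponentially in $T$. By the Brin--Katok theorem, almost every point lies in one of countably many sets $\Gamma$ on which, for some $D,\varrho>0$ and all $n\ge1$,
\[
\mu(B_n(x,\varrho/2))\ge D^{-1}e^{-(h+\gamma)n},\qquad
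\mu(B_n(x,2\varrho))\le De^{-(h-\gamma)n}.
\]
Fix $\Gamma$ and $i<j\le T$, and let $\Gamma'=\{x\in\Gamma:\dist(x_i,x_j)<e^{-\eps T}\}$.

If $x\in\Gamma'$ and $j\le t<j+m$, then $\dist(x_t,x_{t-(j-i)})\le e^{-\eps T/2}$. Repeating this at most $m$ times gives an index $t'<j$, independent of $x$, with $\dist(x_t,x_{t'})\le me^{-\eps T/2}$. For large $T$ it follows that
\[
\Gamma'\cap B_j(x,\varrho)\subset B_{j+m}(x,2\varrho)\qquad\text{for all }x\in\Gamma'.
\]
A maximal $(j,\varrho)$-separated subset of $\Gamma'$ has at most $De^{(h+\gamma)j}$ points. Therefore $\mu(\Gamma')\le D^2e^{2\gamma T-(h-\gamma)m}$. The sum over all $i<j\le T$ and all $T$ is finite, and the Borel--Cantelli lemma concludes the proof.
\end{proof}

The second lemma is the linear part of Pugh's closing lemma \cite{Pu}. We use the formulation of \cite[Theorem A]{We}, for a single branch and with the order of the points reversed.

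\begin{lem}[Pugh]\label{l.pugh}
Let $A_j\colon V_0\to V_j$, $j\ge0$, be isomorphisms of Euclidean spaces, with $A_0=\mathrm{id}$, and let $\delta'>0$. There are $\kappa>2$ and $N\ge1$ with the following property. Let $p_0,\dots,p_n$, $n\ge1$, be distinct points of $V_0$, and let $\mathbb B$ be the ball with centre $p_0$ and radius $\kappa|p_0-p_n|$. Then there are indices $i<k$ and points $c_0,\dots,c_N\in\mathbb B$ with $c_0=p_k$, $c_N=p_i$ and
\[
|A_j(c_j-c_{j+1})|\le\delta'\dist(A_jc_j,A_jQ)\qquad\text{for }0\le j<N,
\]
where $Q=\{p_l:i<l<k\}\cup\partial\mathbb B$.
\end{lem}

\subsection{Proof of Theorem~\ref{t.closing}}
Fix $h''\in(h',h)$. Choose $\varrho>0$ and a compact set $\Lambda_0\subset\Lambda$ of positive measure on which the following hold uniformly: the bound $\mu(B_T(x,\varrho))\le e^{-h''T}$, and Lemma~\ref{l.sep} for each $\eps>0$.

Choose a nonperiodic point $p\in\Lambda_0$ such that the closed balls $B_r=B(p,r)$ satisfy
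\[
\lim_{r\to0}\frac{\mu(B_r\setminus\Lambda_0)}{\mu(B_r)}=0,
\qquad
\liminf_{r\to0}\frac{\mu(B_r)}{r^d}>0.
\]
Almost every point of $\Lambda_0$ will do. Apply Lemma~\ref{l.pugh} to $A_j=Df^j(p)$ and $\delta'=\delta/(4K)$. This gives $N$ and $\kappa$. Put $\lambda=2\kappa+1$.

The second property of $p$ gives arbitrarily small $r$ with $\mu(B_{\lambda r})\le\lambda^{d+1}\mu(B_r)$. We consider only such $r$. When $r$ is small,
\begin{equation}\label{e.density}
\mu(B_{\lambda r}\setminus\Lambda_0)\le\tfrac14\mu(B_r),\qquad \mu(B_r)\ge2r^{d+1}.
\end{equation}
Moreover, the sets $f^j(B_{\lambda r})$, $0\le j\le N$, are at mutual distances bounded below independently of $r$. On the ball of radius $\lambda r$, the maps $F_j=f^j\circ\exp_p$ with $j\le N$ satisfy
\begin{equation}\label{e.almostlinear}
\tfrac12|A_j(u-v)|\le\dist(F_j(u),F_j(v))\le2|A_j(u-v)|.
\end{equation}

For $T>N$, let $X_T$ be the set of $x\in\Lambda_0\cap f^{-T}(\Lambda_0)\cap B_{\lambda r}$ such that $x_0,\dots,x_T$ has a $(\delta,N)$-closing with $a_j\in f^j(B_{\lambda r})$ for $0\le j\le N$. This set is compact.

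\begin{cla}\label{cl.mass}
We have $\mu(\bigcup_TX_T)\ge r^{d+1}$.
\end{cla}

\begin{proof}
Take a typical orbit and two consecutive visits of it to $B_r$. List its visits to $B_{\lambda r}$ between these two, both included, and apply Lemma~\ref{l.pugh} to their images by $\exp_p^{-1}$. Note that $\exp_p(\mathbb B)\subset B_{\lambda r}$. Write $x=\exp_p(p_i)$ and $x_T=\exp_p(p_k)$, so that $T>N$. Put $a_j=F_j(c_j)$ for $0\le j\le N$ and $a_j=x_j$ for $N\le j\le T$.

Let $j<N$ and $l\ne j$. If $a_l\in F_j(\mathbb B)$, then $N<l<T$, and $x_{l-j}$ is a listed visit strictly between $x$ and $x_T$. Thus $a_l\in F_j(Q)$. If $a_l\notin F_j(\mathbb B)$, then every path from $a_j$ to $a_l$ meets $F_j(\partial\mathbb B)$. In both cases \eqref{e.almostlinear} gives $\dist(a_j,a_l)\ge\frac12\dist(A_jc_j,A_jQ)$. Since
\[
\dist(f(a_j),a_{j+1})\le2K|A_j(c_j-c_{j+1})|,
\]
the sequence $(a_j)$ is a $(\delta,N)$-closing.

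Different pairs of consecutive visits to $B_r$ give segments with different initial times and different final times. These segments occur along the orbit with frequency $\mu(B_r)$. By \eqref{e.density}, those with an endpoint outside $\Lambda_0$ have upper frequency at most $\mu(B_r)/2$. The claim follows from Birkhoff's theorem.
\end{proof}

By the claim, $\mu(X_T)\ge r^{d+1}/(2T^2)$ for some $T$. As $p$ is not periodic, $T\to\infty$ when $r\to0$. For $x\in X_T$ and small $r$, Lemma~\ref{l.sep} gives $2\lambda r\ge\dist(x,x_T)\ge e^{-\eps T/2}$. Hence $\mu(X_T)\ge e^{-(d+1)\eps T}$. A maximal $(T,\varrho)$-separated subset of $X_T$ therefore has at least $e^{(h''-(d+1)\eps)T}$ points. For each of them choose a closing as in the definition of $X_T$.

We check \eqref{i.sep}. The width is at most $2\lambda rK^N$, which tends to zero with $r$. Let $s_j=\min_{l\ne j}\dist(a_j,a_l)$. The points $a_0,\dots,a_N$ are far from each other, so Lemma~\ref{l.sep} gives $s_N\ge e^{-\eps T/2}$. For $j<N<l<T$,
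\[
s_{j+1}\le\dist(a_{j+1},a_{l+1})\le\delta s_j+K\dist(a_j,a_l)\le(K+1)\dist(a_j,a_l).
\]
By downward induction, $s_j\ge(K+1)^{-N}e^{-\eps T/2}\ge e^{-\eps T}$ for all $j\le N$. The remaining pairs of points are covered by Lemma~\ref{l.sep}.

Finally, partition $M$ into at most $Ce^{10d\eps T}$ sets of diameter at most $e^{-10\eps T}$. Classify the chosen closings according to the sets containing $a_0,\dots,a_N$, and let $Y$ be the largest class. It satisfies \eqref{i.common}. It satisfies \eqref{i.many} for large $T$ provided that $(d+1+10d(N+1))\eps<h''-h'$. \qed

\section{Exits and entrances}\label{s.exits}

An \emph{Oseledets bundle} is a sum of Oseledets spaces of $\mu$. For two such bundles we write $E\prec_nF$ if
\[
|Df^nu|\le\tfrac12|Df^nv|
\]
for almost every $x$ and all unit vectors $u\in E(x)$, $v\in F(x)$. We write $E\prec F$ if this holds for some $n$. The unit vectors above are at distance at least $\frac12K^{-2n}$, so
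\begin{equation}\label{e.angle}
|u-v|\ge\tfrac14K^{-2n}\max\{|u|,|v|\}\qquad\text{for all }u\in E(x),\ v\in F(x).
\end{equation}
If also $E\oplus F=TM$, the splitting extends to a continuous dominated splitting over $\supp\mu$; see \cite[Appendix B]{BDV}. A nonzero vector $v$ is \emph{$\theta$-close} to a set $E$ of vectors if $\dist(v,E)\le\theta|v|$.

\subsection*{Convention}
We will say that a statement about the sets $Y$ of Theorem~\ref{t.closing} holds \emph{for suitable data} if it holds when the following choices are made in this order. First, $\Lambda\subset\supp\mu$ is a compact set of positive measure, made of typical points, on which the Oseledets splitting is continuous and certain countably many eventual properties hold uniformly. Next, the theorem provides $N$ and $\varrho$. Then $\eps$ is small enough, and finally $T$ is large enough. Finitely many such statements can be arranged to hold together.

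For nearby points $x_t$ and $y_t$ we write $v_t=\exp_{x_t}^{-1}(y_t)$.

\begin{propo}\label{p.pair}
Let $TM=S\oplus S'=G'\oplus G$ be two splittings into Oseledets bundles with $S\prec S'$ and $G'\prec G$. Counting multiplicities, let $\sigma^-$ be the sum of the absolute values of the negative exponents in $S'$, and let $\sigma^+$ be the sum of the positive exponents in $G'$. Assume that
\[
\min\{\sigma^-,\sigma^+\}=0,\qquad\max\{\sigma^-,\sigma^+\}<h'<h.
\]
Let $\theta\in(0,1)$. Then, for suitable data, there are $x,y\in Y$ and $N<t_0<t_1<T$ such that $v_{t_0}$ is $\theta$-close to $G(x_{t_0})$, $v_{t_1}$ is $\theta$-close to $S(x_{t_1})$, and both have length at most $e^{-3\eps T}$.
\end{propo}

We first show that orbits which separate quickly do so along $G$.

\begin{lem}\label{l.escape}
Assume that $\sigma^+=0$, and let $\eps,\theta>0$. There is $\varrho_1>0$ such that the following holds eventually. If $0\le i\le j\le T$, if $0<\dist(x_t,y_t)\le\varrho_1$ for $i\le t\le j$, and if $v_j$ is not $\theta$-close to $G$, then $|v_j|\le e^{\eps T}|v_i|$.
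\end{lem}

\begin{proof}
Decreasing $\theta$, we may assume that no vector is $\theta$-close to both $G'$ and $G$. Choose $m$ such that $\varphi=\log^+\|Df^m|_{G'}\|$ satisfies $\int\varphi\,d\mu+\log2<\eps m/2$. Choose $\theta'<\theta$ such that $|Df^mv|\le\frac32e^{\varphi}|v|$ whenever $v$ is $\theta'$-close to $G'$. By domination there is $k$ such that, for $k\le k'\le2k$, the map $Df^{-k'}$ sends vectors which are not $\theta$-close to $G$ to vectors which are $\theta'/2$-close to $G'$.

Let $\varrho_1$ be small. Uniform continuity of the derivatives and backward induction show that $v_t$ is $\theta'$-close to $G'$ for $i\le t\le j-k$. They also give
\[
|v_{t+m}|\le2e^{\varphi(x_t)}|v_t|\qquad\text{for }i\le t\le j-k-m.
\]
Eventually $\sum_{t=0}^T(\varphi(x_t)+\log2)\le\eps mT/2$. The terms are nonnegative, so their sum over some residue class modulo $m$ is at most $\eps T/2$. Multiplying along this class gives $|v_j|\le K^{k+2m}e^{\eps T/2}|v_i|$, which proves the lemma.
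\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.pair}]
About $Y$ we use only item \eqref{i.many} of Theorem~\ref{t.closing} and the following consequence of item \eqref{i.common}:
\begin{equation}\label{e.ends}
\dist(x_N,y_N)\le e^{-10\eps T},\qquad\dist(x_T,y_T)\le e^{-10\eps T}\qquad(x,y\in Y).
\end{equation}
We treat the case $\sigma^+=0$. The case $\sigma^-=0$ is obtained by reading the segments backwards, both here and in Lemma~\ref{l.escape}.

Call $(x,y,t)$ an \emph{entrance} if $x,y\in Y$, $N\le t\le T$, the vector $v_t$ is $\theta$-close to $S(x_t)$, and $e^{-5\eps T}\le|v_t|\le e^{-3\eps T}$.

\begin{cla}\label{cl.entrance}
For suitable data there is an entrance.
\end{cla}

Assume the claim and let $(x,y,t_1)$ be an entrance. By \eqref{e.ends}, $N<t_1<T$. Let $t_0$ be the first time after $N$ with $\dist(x_{t_0},y_{t_0})\ge e^{-7\eps T}$. Then $|v_{t_0}|\le Ke^{-7\eps T}$, so $t_0<t_1$. Since $|v_{t_0}|\ge e^{3\eps T}|v_N|$, Lemma~\ref{l.escape} shows that $v_{t_0}$ is $\theta$-close to $G$. This proves the proposition.
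\end{proof}

\begin{proof}[Proof of Claim~\ref{cl.entrance}]
For $z\in\supp\mu$ let $\Phi_m(z)=\prod_i\max\{1,s_i\}$, where the $s_i$ are the singular values of $Df^{-m}|_{S'(z)}$. By the Oseledets theorem, $\frac1m\int\log\Phi_m\,d\mu\to\sigma^-$.

Suppose that there is no entrance, and put $r=e^{-4\eps T}$. Call $Y'\subset Y$ \emph{small at time $t$} if $\{y_t:y\in Y'\}$ has diameter at most $r$. We show that there is $D\ge1$, independent of $m$, such that for each $m$ and all large $T$:
\begin{itemize}
\item[$(*)$] if $N+m\le t\le T$, a nonempty set $Y'$ which is small at time $t$ can be divided into at most $D\min_{y\in Y'}\Phi_m(y_t)$ sets which are small at time $t-m$.
\end{itemize}

Let $x\in Y'$ realise the minimum. Let $\pi$ be the projection onto $S'$ along $S$. For $y\in Y'$ put $\tilde y=\exp_{x_{t-m}}^{-1}(y_{t-m})$. Any two points $y,y'\in Y'$ satisfy $\dist(y_{t-m},y'_{t-m})\le K^mr\le e^{-3\eps T}$. If this distance exceeds $r$, then $\tilde y'-\tilde y$ is not $\theta/2$-close to $S(x_{t-m})$, because there is no entrance and $S$ is uniformly continuous. Hence in all cases
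\[
\dist(y_{t-m},y'_{t-m})\le\max\Bigl\{r,\ \frac3\theta\,|\pi\tilde y'-\pi\tilde y|\Bigr\}.
\]
On the other hand, $\pi\tilde y=Df^{-m}(\pi v_t)+o(r)$ as $T\to\infty$. So the vectors $\pi\tilde y$ lie within distance $r$ of the image by $Df^{-m}$ of the ball of radius $\|\pi\|r$ in $S'(x_t)$. This region is covered by at most $D\Phi_m(x_t)$ sets of diameter $\theta r/3$, where $D$ depends only on $d$, $\theta$ and $\sup\|\pi\|$. This proves $(*)$.

Choose $\sigma\in(\sigma^-,h')$, and then $m$ with $\int\log(D\Phi_m)\,d\mu<\sigma m$. Eventually
\[
\sum_{t=0}^T\log(D\Phi_m(y_t))\le\sigma mT.
\]
For each $y\in Y$ there is thus a residue class modulo $m$ over which the sum is at most $\sigma T$. Keep a subset $Y_0\subset Y$, with $\card Y_0\ge\card Y/m$, for which the class is the same.

By \eqref{e.ends}, $Y_0$ is small at the last time $t\le T$ of this class. Apply $(*)$ repeatedly, down to the first time $t\ge N$ of the class. Give weight $1$ to $Y_0$, and at each step share the weight of a set equally among its nonempty parts. Each final part has weight at least $e^{-\sigma T}$, so there are at most $e^{\sigma T}$ of them. Two points of one final part stay $K^{m+N}r$-close during $[0,T]$. They coincide, since $Y$ is $(T,\varrho)$-separated. Thus $\card Y\le me^{\sigma T}$, which contradicts $\card Y\ge e^{h'T}$ for large $T$.
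\end{proof}

\section{Linear models along closed orbits}\label{s.linear}

\subsection{Exchange of directions}
Let $L_k\colon V_k\to V_{k+1}$ be isomorphisms of Euclidean spaces. A \emph{$\theta$-chain of length $m$} is a sequence of nonzero vectors $w_k\in V_k$, $0\le k\le m$, with
\[
|L_k^{-1}w_{k+1}-w_k|\le\theta|w_k|\qquad\text{for }0\le k<m.
\]
Multiplying the maps $L_k$ by scalars only rescales the chains. The following lemma is a form of \cite[Proposition 3.1]{BV}. We include the short proof.

\begin{lem}\label{l.swap}
Let $\theta\in(0,1)$ and $n\ge1$. Let $u,v\in V_0$ be unit vectors, with images $u_k,v_k\in V_k$. If
\begin{equation}\label{e.swap}
|v_n|\le\theta^3(1+\theta^2)^{n-1}|u_n|,
\end{equation}
then there is a $\theta$-chain of length $n+1$ from $v$ to a multiple of $u_{n+1}$.
\end{lem}

\begin{proof}
If some $v_k$ with $k\le n$ is $\theta$-close to the line $\mathbb Ru_k$, follow $v$ up to time $k$ and then follow the orthogonal projection of $v_k$ to that line. Otherwise $|v_k+bu_k|\ge\theta|b||u_k|$ for all $b\in\mathbb R$ and $k\le n$. Put $b_k=\theta(1+\theta^2)^{k-1}$ and take
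\[
w_0=v,\qquad w_k=v_k+b_ku_k\quad(1\le k\le n),\qquad w_{n+1}=b_nu_{n+1}.
\]
The errors are $\theta$ for $k=0$, $\theta^2b_k|u_k|$ for $0<k<n$, and $|v_n|\le\theta^2b_n|u_n|$ for $k=n$. Each is at most $\theta|w_k|$.
\end{proof}

Let $N_0(\theta)$ be the least integer $n$ with $\theta^3(1+\theta^2)^{n-1}\ge2$.

\subsection{The periodic cocycle}
Let $\chi$ be an exponent of $\mu$. Let $E^-$, $E^0$ and $E^+$ be the Oseledets bundles of the exponents smaller than, equal to, and larger than $\chi$. Put $E^{\cs}=E^-\oplus E^0$. Let $|\chi|<\delta<1/10$. Choose $\beta\in(0,\delta)$ such that all other exponents differ from $\chi$ by more than $2\beta$. Tangent spaces at nearby points are compared by parallel transport.

\begin{propo}\label{p.model}
Let $\theta\in(0,1)$ and $N_1\ge N_0=N_0(\theta)$. For suitable data, the following holds for every $x\in Y$, with $a_j=a_j(x)$. There are isomorphisms $L_j\colon T_{a_j}M\to T_{a_{j+1}}M$ for $j\in\Z/T\Z$, an invariant splitting $E^-_j\oplus E^0_j\oplus E^+_j$, and an invariant family of hyperplanes $E^{\sss}_j$ of $E^{\cs}_j=E^-_j\oplus E^0_j$ containing $E^-_j$, such that:
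\begin{enumerate}
\item\label{i.close} $L_j$ is $C\delta$-close to $Df(a_j)$.
\item\label{i.bundles} The splitting at $a_j$ is the image of $E^-\oplus E^0\oplus E^+$ at $x_j$ by a map $\delta$-close to parallel transport. This map is the identity for $N\le j\le T$.
\item\label{i.growth} For $0\le k\le T$, the compositions $L^k$ of $k$ consecutive maps satisfy, on unit vectors,
\begin{align*}
|L^kv|&\le e^{-3\beta k+\eps T}\ \text{ on }E^-_j, &
|L^kv|&\le e^{-\beta k+\eps T}\ \text{ on }E^{\cs}_j,\\
|L^kv|&\ge e^{-\beta k-\eps T}\ \text{ on }E^0_j, &
|L^kv|&\ge e^{\beta k-\eps T}\ \text{ on }E^+_j.
\end{align*}
\item\label{i.chain1} If $E^{\cs}\prec_{N_1}E^+$ fails, there is a $\theta$-chain of length $N_1+1$ from some $E^+_j$ to $E^{\cs}_{j+N_1+1}$.
\item\label{i.chain2} If $\dim E^0\ge2$, or if $E^-\prec_{N_0}E^0$ fails, there are $j$ and $m$ such that every nonzero vector of $E^0_j$ starts a $\theta$-chain of length $m$ ending in $E^{\sss}_{j+m}$. The integer $m$ does not depend on $T$.
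\end{enumerate}
\end{propo}

\begin{proof}
We will use that, for any set $W$ of positive measure and any $0<a<b$, eventually $x_t\in W$ for some $t\in[aT,bT]$.

The points $x$ and $x_T=a_0$ lie in $\Lambda$ and are $\eps$-close. For small $\eps$ there is thus a map $P_0\colon T_xM\to T_{a_0}M$, $\delta$-close to parallel transport, which sends the three bundles at $x$ to those at $x_T$. For $0<j\le T$ let $P_j\colon T_{x_j}M\to T_{a_j}M$ be parallel transport. Start with
\[
L_j=e^{-\chi-\beta}P_{j+1}\,Df(x_j)\,P_j^{-1}\quad(0\le j<T),\qquad E^*_j=P_jE^*(x_j).
\]
If $\dim E^0=1$, keep these maps and put $E^{\sss}_j=E^-_j$.

If $\dim E^0\ge2$, we modify a bounded number of the maps to obtain an invariant hyperplane of $E^0$. Choose a set $\Lambda_1$ of positive measure on which the projection onto $E^0$ along $E^-\oplus E^+$ has norm at most some $D\ge1$. Consider the action of the first returns to $\Lambda_1$ on covectors of $E^0$. As $E^0$ carries one exponent, the ratio of the growths of two covectors after $n$ returns is $e^{o(n)}$ almost everywhere. So there are $n$ and a set $W\subset\Lambda_1$ of positive measure with two properties. On $W$ the $(n+1)$-st return time is bounded, and \eqref{e.swap} holds for all pairs of unit covectors, with $\delta/D$ in place of $\theta$.

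Take a visit of $x$ to $W$ at a time in $[T/8,T/4]$, and consider the time window from that visit to the $(n+1)$-st subsequent return to $\Lambda_1$. Choose a hyperplane $H$ of $E^0$ at the end of the window. Carry it by $L$ around the cycle to a hyperplane $H'$ at the beginning of the window. Apply Lemma~\ref{l.swap} to the annihilating covectors. It shows that $H'$ is sent to $H$ if, at the visits to $\Lambda_1$ in the window, we insert suitable rotations of $E^0$ which are $2\delta/D$-close to the identity. Extended by the identity on $E^-\oplus E^+$, these rotations are $2\delta$-close to the identity. After inserting them, the orbit $(H_j)$ of $H$ is periodic. Put $E^{\sss}_j=E^-_j\oplus H_j$.

Items \eqref{i.close} and \eqref{i.bundles} hold by construction. By the Oseledets theorem, the cocycle $e^{-\chi-\beta}Df$ eventually satisfies the estimates in \eqref{i.growth} on every subsegment of $x_0,\dots,x_T$, with $\eps/4$ in place of $\eps$. The index $0$ and the window cut an arc of $\Z/T\Z$ into at most three such subsegments, and they contribute only a bounded factor. This gives \eqref{i.growth}.

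For $T/2\le j<T$, the map $L_j$ is a scalar multiple of $Df(x_j)$. Under the hypothesis of \eqref{i.chain1}, there is a set of positive measure on which some unit vectors $u\in E^{\cs}$ and $v\in E^+$ satisfy \eqref{e.swap} with $n=N_1$. Apply Lemma~\ref{l.swap} at a visit to this set during $[T/2,3T/4]$.

The proof of \eqref{i.chain2} is the same. If $\dim E^0=1$, use $u\in E^-$, $v\in E^0$ and $n=N_0$. If $\dim E^0\ge2$, choose $n$ and a set of positive measure on which \eqref{e.swap} holds for all unit $u,v\in E^0$, and take $u\in H_j$.
\end{proof}

We always take $\eps<\beta/2$. Then \eqref{i.growth} gives, for all $j$ and all $k\ge0$,
\begin{equation}\label{e.lap}
\|L^T|_{E^{\cs}_j}\|,\ \|L^{-T}|_{E^+_j}\|\le e^{-\beta T/2},
\qquad
\|L^k|_{E^{\cs}_j}\|,\ \|L^{-k}|_{E^+_j}\|\le e^{\eps T}.
\end{equation}

\section{Strong homoclinic intersections}\label{s.strong}

Let $A$ be a periodic orbit with exactly one multiplier of modulus one, counted with multiplicity. Its strong stable and strong unstable manifolds are those associated with the multipliers inside and outside the unit circle. A \emph{strong homoclinic intersection} is a point outside $A$ which lies on both.

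\begin{thm}\label{t.strong}
Let $\cU$ be a neighbourhood of $f_0\in\Diff^1(M)$. There are a neighbourhood $\cV$ of $f_0$ and $\chi_0>0$ with the following property. If some $f\in\cV$ has an ergodic measure $\mu$ with
\[
\min_i|\chi_i(\mu)|<\min\{h(\mu),\chi_0\},
\]
then some diffeomorphism in $\cU$ has a strong homoclinic intersection.
\end{thm}

\subsection{Two local perturbations}
Let $g$ be a diffeomorphism with $\|Dg^{\pm1}\|\le K$, and let $\tau>0$ be small. We use two standard constructions with bump functions.

\subsubsection*{Jumps}
Let $Z\subset M$ and put $s(z)=\dist(z,Z\setminus\{z\})$. Suppose that for finitely many isolated points $z\in Z$ we are given targets $z'$ with $\dist(g(z),z')\le\tau s(z)$. Then there is a map, $C\tau$-close to $g$ in the $C^1$-distance, which sends each of these points to its target and agrees with $g$ near every other point of $Z$.

Indeed, in local charts we add to $g$ the vector from $g(z)$ to $z'$, multiplied by a bump function supported in $B(z,s(z)/3)$. These balls are pairwise disjoint.

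\subsubsection*{Linearisation}
Let $(a_j)$ be a periodic orbit of $g$, and let $R$ be so small that the balls $B(a_j,2R)$ are disjoint. Read $g$ in the exponential charts at the points $a_j$. Suppose that $\|Dg-L_j\|\le\tau$ on $B(a_j,2R)$, for some linear maps $L_j$. Replace $g$ on this ball by $g+\psi\cdot(L_j-g)$, where $\psi$ is a bump function equal to $1$ on $B(a_j,R)$. The new map is $C\tau$-close to $g$ and equals $L_j$ on $B(a_j,R)$. The image of a vector $v$ changes by at most $|L_jv-g(v)|\le\tau|v|$. This is Franks' construction \cite{Fr}.

\subsection{Constants and cases}
We begin the proof of Theorem~\ref{t.strong}. Shrinking $\cU$, assume that $\|Dg^{\pm1}\|\le K$ on $\cU$. Choose $\eta>0$ such that every $C^1$-map which is $2\eta$-close to $f_0$ belongs to $\cU$. Let $\cV$ be the $\eta$-ball about $f_0$. Our perturbations will have total size at most
\begin{equation}\label{e.size}
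C\bigl(\sqrt\theta+\theta_1/\alpha+\delta/\theta_1\bigr).
\end{equation}
The constants are chosen in the following order, so that \eqref{e.size} is smaller than $\eta$. None of them depends on $f$ or $\mu$.

First take $\theta$ small and put $N_0=N_0(\theta)$. Next take a multiple $N_1$ of $N_0$ so large that, when $\dim E^0=1$,
\begin{equation}\label{e.trans}
E^-\prec_{N_0}E^0\prec_{N_0}E^+
\quad\Longrightarrow\quad
E^{\cs}\prec_{N_1}E^+\ \text{ and }\ E^-\prec_{N_1}E^0\oplus E^+.
\end{equation}
This is possible by \eqref{e.angle}: up to a factor depending on $K$ and $N_0$, vectors of $E^{\cs}$ grow at most as fast as $E^0$, and vectors of $E^0\oplus E^+$ grow at least as fast. Put $\alpha=K^{-2N_1}/8$. Take $\theta_1$ much smaller than $\alpha$, then $\delta$ much smaller than $\theta_1$, and put $\chi_0=\delta$. We make the same choices for $f_0^{-1}$ and $\cU^{-1}$, and reduce $\cV$ and $\chi_0$ so that they serve for both.

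Let $f$ and $\mu$ be as in the theorem. Let $\chi$ be an exponent of least absolute value, and fix $h'$ with $|\chi|<h'<h(\mu)$. After replacing $f$ by $f^{-1}$ if necessary, we are in one of two cases.
\begin{itemize}
\item[(I)] $\dim E^0=1$ and $E^-\prec_{N_0}E^0\prec_{N_0}E^+$.
\item[(II)] Either $\dim E^0=1$ and $E^-\prec_{N_0}E^0$ fails, or $\dim E^0\ge2$ and $\chi\le0$.
\end{itemize}
Put $G=E^+$. Put $S=E^-$ in case (I) and $S=E^{\cs}$ in case (II). We say that we are in the \emph{dominated situation} if $E^{\cs}\prec_{N_1}E^+$. By \eqref{e.trans}, this includes case (I).

In the dominated situation Proposition~\ref{p.pair} applies to $S$ and $G$. Indeed, by the choice of $\chi$, the exponents of $E^-$ are negative and those of $E^+$ are positive. So one of $\sigma^-,\sigma^+$ vanishes and the other is at most $|\chi|$.

Choose suitable data for Proposition~\ref{p.model}. In the dominated situation, choose them also for Proposition~\ref{p.pair}, with $\theta_1$ in place of $\theta$, and take the resulting $x,y,t_0,t_1$. Otherwise take any $x=y\in Y$. Write $a_j=a_j(x)$ and $A=\{a_j\}$.

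\subsection{Closing and linearising}
Let $j<N$, and let $s'_j\ge e^{-\eps T}$ be the distance from $a_j(y)$ to the other points of the closing of $y$. By item \eqref{i.common} of Theorem~\ref{t.closing}, for large $T$ and $N\le t<T$,
\[
\dist(a_j,y_t)\ge s'_j/2,\qquad
\dist(f(a_j),a_{j+1})\le\delta s'_j+(K+1)e^{-10\eps T}\le2\delta s'_j.
\]
Together with the definition of a closing, this allows us to make jumps at $a_0,\dots,a_{N-1}$, with $\tau=4\delta$ and $Z=A\cup\{y_t:N\le t<T\}$. We obtain $g_1$, which is $C\delta$-close to $f$. For this map $A$ is a periodic orbit and $y_N,\dots,y_T$ is still an orbit segment.

Put $R=e^{-\eps T}/10$. Linearise $g_1$ along $A$ with the maps $L_j$ of Proposition~\ref{p.model}. Since $Df$ is uniformly continuous and $T$ is large, this costs $C\delta$. Call the result $g_2$. From now on we identify points near $a_j$ with vectors of $T_{a_j}M$. The charts distort distances by a factor at most $2$.

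\subsection{A homoclinic orbit}
Let $S_j$ be $E^-_j$ in case (I) and $E^{\cs}_j$ in case (II).

\begin{lem}\label{l.homoclinic}
There is a perturbation $g_3$ of $g_2$, of size at most $C(\theta+\theta_1/\alpha+\delta/\theta_1)$, which equals $L$ near $A$ and has an orbit $(z_t)_{t\in\Z}$ disjoint from $A$ with the following property. For $t$ near $-\infty$ it is an $L$-orbit in the spaces $E^+_j$, and for $t$ near $+\infty$ it is an $L$-orbit in the spaces $S_j$.
\end{lem}

We call these two ends the \emph{backward tail} and the \emph{forward tail}.

\begin{proof}[Proof in the dominated situation]
By \eqref{e.angle} and item \eqref{i.bundles} of Proposition~\ref{p.model},
\begin{equation}\label{e.alpha}
|u-w|\ge\alpha\max\{|u|,|w|\}\qquad\text{for }u\in E^+_j,\ w\in S_j.
\end{equation}
The point $y_{t_0}$ is not in $A$, because its distance to $a_{t_0}$ is positive and smaller than $e^{-\eps T}$. Since $A$ is $g_1$-invariant, none of $y_N,\dots,y_T$ is in $A$. These points are at mutual distances at least $10R$, so each ball $B(a_j,4R)$ contains at most one of them. Define
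\begin{align*}
\cG_j&=\{u\in E^+_j:|L^{-k}u|\le R\text{ for all }k\ge0\},\\
\cS_j&=\{w\in S_j:|L^kw|\le R\text{ for all }k\ge0\}.
\end{align*}
By \eqref{e.lap}, these sets contain all vectors of length at most $e^{-3\eps T}$ in the respective spaces.

Call a time $t$ \emph{outgoing} if $y_t$ lies in some $B(a_j,2R)$ and, as a vector, is $\theta_1$-close to $\cG_j$. Define \emph{incoming} times in the same way with $\cS_j$. By \eqref{e.alpha}, no time is both. The time $t_0$ is outgoing and $t_1$ is incoming. Shrinking the interval $[t_0,t_1]$, we may assume that no time strictly inside it is outgoing or incoming.

Let $u$ and $w$ be the vectors approximating $y_{t_0}$ and $y_{t_1}$ in these definitions, and put
\[
z_t=\begin{cases}
L^{t-t_0}u,&t\le t_0,\\
y_t,&t_0<t\le t_1,\\
L^{t-t_1}w,&t>t_1.
\end{cases}
\]
Both tails stay in the balls where $g_2=L$. So $g_2(z_t)=z_{t+1}$, except at the times listed below. For each of them we compare the error with the distance from $z_t$ to $A$ and to all other terms of the sequence.
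\begin{itemize}
\item $t=t_0$. The error is at most $C\theta_1|u|$. The other terms in the same ball $B(a_j,4R)$ are the vectors $L^{-lT}u$, $l\ge1$, which are much shorter than $u$ by \eqref{e.lap}, and vectors of $S_j$. By \eqref{e.alpha}, the distance is at least $\alpha|u|/C$.
\item $t=t_1$. In the same way, the error is at most $C\theta_1|w|$ and the distance is at least $\alpha|w|/C$.
\item $t_0<t<t_1$, and $y_t$ is a vector $v$ in some $B(a_j,2R)$. The error comes from the linearisation and is at most $C\delta|v|$. The other terms in $B(a_j,4R)$ belong to $\cG_j\cup\cS_j$. As $t$ is neither outgoing nor incoming, the distance is at least $\theta_1|v|/C$.
\end{itemize}
Jumps with $\tau=C(\theta_1/\alpha+\delta/\theta_1)$ and $Z=A\cup\{z_t\}$ now give $g_3$.
\end{proof}

\begin{proof}[Proof in the remaining situation]
We are in case (II). Item \eqref{i.chain1} of Proposition~\ref{p.model} gives a $\theta$-chain $w_0,\dots,w_m$ from $E^+$ to $E^{\cs}$, with $m=N_1+1$. Extend it by the backward $L$-orbit of $w_0$ and the forward $L$-orbit of $w_m$. Multiply the whole sequence by a small scalar, so that it lies where $g_2=L$.

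For $0\le k\le m$, the other terms in the tangent space containing $w_k$ are $L^{k-lT}w_0$ and $L^{k-m+lT}w_m$, with $l\ge1$. By \eqref{e.lap}, their lengths are at most $C^me^{-\beta T/2}|w_k|$. This is less than $|w_k|/2$ for large $T$. Jumps with $\tau=C\theta$ make the sequence an orbit.
\end{proof}

\subsection{Reaching the strong stable direction}

\begin{lem}\label{l.ss}
After a further perturbation of size at most $C\sqrt\theta$, the conclusion of Lemma~\ref{l.homoclinic} holds with the forward tail in the spaces $E^{\sss}_j$.
\end{lem}

\begin{proof}
Suppose that the forward tail is not already in $E^{\sss}$. Then we are in case (II), and the tail has a nonzero component along $E^0$. By item \eqref{i.growth} of Proposition~\ref{p.model}, its angle with $E^0$ tends to zero.

Let $j$ and $m$ be as in item \eqref{i.chain2} of that proposition. A sufficiently late term $w_0$ of the tail in $T_{a_j}M$ then starts a $2\theta$-chain $w_0,\dots,w_m$ ending in $E^{\sss}$. We take $w_0$ so late that all vectors introduced below lie where $g_3=L$, far from the finitely many terms between the two tails.

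Replace the future of $w_0$ by this chain, followed by the forward $L$-orbit of $w_m$. For $0\le k\le m$, the other terms near $a_{j+k}$ are of three kinds:
\begin{itemize}
\item earlier terms $L^{k-lT}w_0$ of the old forward tail, which are longer than $4|w_k|$;
\item later terms $L^{k-m+lT}w_m$, which are shorter than $|w_k|/4$;
\item terms of the backward tail, which lie in $E^+$.
\end{itemize}
The two length bounds follow from \eqref{e.lap}, because $m$ does not depend on $T$.

If no $w_k$ is $\sqrt\theta$-close to $E^+$, each $w_k$ is at distance at least $\sqrt\theta|w_k|/C$ from $A$ and from the other terms. The errors are at most $C\theta|w_k|$, so jumps with $\tau=C\sqrt\theta$ conclude the proof.

Otherwise, let $w_k$ be the last vector of the chain which is $\sqrt\theta$-close to $E^+$, and let $u$ be its orthogonal projection to $E^+$. Replace $w_k$ and all its past by $u$ and its backward $L$-orbit. The error at $u$ is at most $C\sqrt\theta|u|$, and the other terms in its tangent space are shorter than $|u|/2$. The previous estimate applies to $w_{k+1},\dots,w_m$. Jumps with $\tau=C\sqrt\theta$ again conclude the proof.
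\end{proof}

\subsection{End of the proof of Theorem~\ref{t.strong}}
Both tails now lie in the invariant hyperplanes $\Pi_j=E^{\sss}_j\oplus E^+_j$ of $T_{a_j}M$. The map $L^T$ acts on $T_{a_0}M/\Pi_0$ as multiplication by a real number $\lambda$, which is an eigenvalue of $L^T|_{E^0_0}$. By item \eqref{i.growth} of Proposition~\ref{p.model},
\[
1\le|\lambda|^{-1/T}\le e^{\beta+\eps}\le1+C\delta.
\]
Let $Q_j$ be the linear map which is the identity on $\Pi_j$ and multiplies its orthogonal complement by $|\lambda|^{-1/T}$. Linearise once more, with the maps $Q_{j+1}L_j$, in balls so small that they meet the homoclinic orbit only in its tails. This costs $C\delta$. It does not change the map on the hyperplanes $\Pi_j$, so the homoclinic orbit survives.

The orbit $A$ now has one multiplier equal to $\pm1$. By \eqref{e.lap}, its other multipliers lie inside the unit circle on $E^{\sss}$ and outside it on $E^+$. The map is linear near $A$, so the local strong stable and strong unstable manifolds are neighbourhoods of $0$ in $E^{\sss}_j$ and $E^+_j$. The homoclinic orbit therefore consists of strong homoclinic intersections. The total perturbation is bounded by \eqref{e.size}, so the resulting diffeomorphism belongs to $\cU$. \qed

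\section{Robust cycles}\label{s.robust}

We use two known results. The first is due to Bonatti and D\'iaz.

\begin{thm}[Theorem 2.4 in \cite{BD}]\label{t.BD}
A diffeomorphism with a strong homoclinic intersection belongs to $\overline{\RC(M)}$.
\end{thm}

\begin{thm}[Theorem 1 in \cite{BBD}]\label{t.BBD}
If $d\ge3$, then $\NH^+(M)$ contains an open and dense subset of $\RC(M)$.
\end{thm}

When $d\le2$ the set $\RC(M)$ is empty, so the last statement also holds.

\subsection{Proof of Theorem~\ref{t.ruelle}}
Apply Theorem~\ref{t.strong} to the neighbourhood $\cU=\Diff^1(M)\setminus\overline{\RC(M)}$ of $f$. By Theorem~\ref{t.BD}, no diffeomorphism in $\cU$ has a strong homoclinic intersection. So the resulting $\cV$ and $\chi_0$ have the required property. \qed

\subsection{Proof of Theorem~\ref{t.closure}}
Theorems~\ref{t.ruelle} and~\ref{t.BBD} give
\[
\NH^+(M)\subset\overline{\RC(M)}\subset\overline{\operatorname{int}\NH^+(M)}\subset\overline{\NH^+(M)}.
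\]
Now take closures. \qed

\subsection{Proofs of Corollaries~\ref{c.dichotomy} and~\ref{c.katok}}
The open sets
\[
\RC(M)\cap\operatorname{int}\NH^+(M)
\qquad\text{and}\qquad
\Diff^1(M)\setminus\overline{\RC(M)}
\]
have dense union, by Theorem~\ref{t.BBD}. The second is disjoint from $\NH^+(M)$, by Theorem~\ref{t.closure}. This proves the first part of Corollary~\ref{c.dichotomy}. The second part holds because $\NH^+(M)$ and $\RC(M)$ have the same closure.

Let $f$ be as in Corollary~\ref{c.katok}. By Theorem~\ref{t.ruelle}, each of its ergodic measures with positive entropy is hyperbolic. For a $C^r$-diffeomorphism with $r>1$, the entropy of such a measure is a limit of entropies of horseshoes. This is Katok's theorem \cite{Ka}; see \cite{ACW} for a proof in any dimension. The variational principle now gives the first assertion. The other two follow, because they hold for each horseshoe. \qed

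\end{document}
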